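\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=430pt,heightrounded]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Spectral inequalities at high energy]
{Spectral inequalities at high energy and observability of the Schr\"odinger equation from thick sets in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a spectral inequality for the Laplacian in $\R^d$ in which the exponential factor depends only on the length of the spectral interval. The position $\lambda$ of the interval costs a factor $\lambda^\eps$, and the sensor set is an arbitrary measurable thick set. We also show that the Schr\"odinger equation in $\R^d$ is observable in every positive time, with an arbitrarily small loss of derivatives, if and only if the sensor set is thick. No periodicity, regularity or geometric control is assumed. Applications are given to sets of positive measure on flat tori of any dimension and to the polynomial decay of damped waves. The proofs rest on a new lower bound for weighted norms of solutions in terms of the geometric means of the weight along wave packets.
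\end{abstract}

\maketitle

\section{Introduction}
Let $H=-\Delta$ be the free Schr\"odinger operator in $\R^d$, $d\ge1$. For a bounded interval $I$, the spectral subspace $Ran(P_I(H))$ consists of the functions in $L^2(\R^d)$ whose Fourier transforms are supported in the shell $\{\eta:|\eta|^2\in I\}$. A measurable set $\omega\subset\R^d$ is thick if there are $a,\delta>0$ such that
\begin{equation}\label{thick}
|\omega\cap (x+[0,a]^d)|\ge\delta a^d\quad\text{for all }x\in\R^d.
\end{equation}
For such sets, the Logvinenko--Sereda theorem \cite{LS74}, in the quantitative form due to Kovrijkine \cite{K01}, gives
\begin{equation}\label{LS}
\|f\|_{L^2(\R^d)}\le e^{C\sqrt\lambda}\|f\|_{L^2(\omega)}\quad\text{for all } f\in Ran(P_{[0,\lambda]}(H)),\ \lambda\ge1,
\end{equation}
where $C=C(d,a,\delta)$. This is the model for the spectral inequalities studied by Malinnikova and Zhu \cite{MZ25} and in the works cited there. It also explains why the heat equation is null controllable exactly from thick sets \cite{EV18,WWZZ19}: dissipation compensates for the factor $e^{C\sqrt\lambda}$.

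The Schr\"odinger and wave equations have no such dissipation. For them one needs a much smaller constant when $I$ is a short interval at high energy. Our first result provides it.

\begin{theorem}\label{th1}
Let $\omega\subset\R^d$ satisfy \eqref{thick} and let $\eps>0$. Then, for all $\lambda\ge1$ and $\ell>0$,
\begin{equation}\label{spec}
\|f\|_{L^2(\R^d)}\le C_\eps\lambda^\eps e^{C\sqrt\ell}\|f\|_{L^2(\omega)}\quad\text{for all } f\in Ran(P_{[\lambda-\ell,\lambda]}(H)).
\end{equation}
Here $C$ depends only on $d,a,\delta$, and $C_\eps$ depends also on $\eps$.
\end{theorem}

For $d\ge2$ and $1\le\ell\le\lambda$, the order $\sqrt\ell$ cannot be improved. To see this, take $\omega=\{|\cos x_1|\le1/2\}$ and $f=(\cos x_1)^kf_1(x_1)f_2(x')$, where $k\approx\sqrt\ell/2$, $f_1$ has small frequencies, and $f_2$ has energies in $[\lambda-\ell,\lambda-\ell/2]$.

Our second result characterizes the sensor sets for the Schr\"odinger equation, up to an arbitrarily small loss of derivatives.

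\begin{theorem}\label{th2}
For a measurable set $\omega\subset\R^d$, the following are equivalent.\\
(i) The set $\omega$ is thick.\\
(ii) For every $T>0$ and every $\eps>0$ there is $C$ such that
\begin{equation}\label{obs}
\|u_0\|_{H^{-\eps}(\R^d)}^2\le C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\omega)}\,dt\quad\text{for all }u_0\in L^2(\R^d).
\end{equation}
(iii) The inequality \eqref{obs} holds for some $T,\eps,C>0$.
\end{theorem}

We can also treat sets that change in time. Let $g_{y,\xi}(x)=(2\pi)^{-d/4}e^{i\xi\cdot x-|x-y|^2/4}$. The next theorem says that it is enough to test observability on these Gaussians.

\begin{theorem}\label{th3}
Let $E\subset\R^d\times(0,T)$ be measurable and suppose that
\begin{equation}\label{test}
\int_E|e^{it\Delta}g_{y,\xi}|^2\,dx\,dt\ge\gamma>0\quad\text{for all }y,\xi\in\R^d.
\end{equation}
Then for every $\eps>0$ there is $C=C(d,T,\gamma,\eps)$ such that
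\[
\|u_0\|_{L^2(\R^d)}\le C\lambda^\eps\|e^{it\Delta}u_0\|_{L^2(E)}\quad\text{for all }u_0\in Ran(P_{[0,\lambda]}(H)),\ \lambda\ge1.
\]
\end{theorem}

\begin{corollary}\label{c:torus}
Let $\T^d$ be any flat torus, and let $E\subset\T^d\times(0,T)$ satisfy $|E|\ge\gamma>0$. If $u_0$ is a linear combination of Laplace eigenfunctions with eigenvalues at most $\lambda$, where $\lambda\ge1$, then
\[
\|u_0\|_{L^2(\T^d)}\le C(\T^d,T,\gamma,\eps)\,\lambda^\eps\|e^{it\Delta}u_0\|_{L^2(E)}.
\]
In particular, for normalized eigenfunctions $\phi_\lambda$, the measure of $\{|\phi_\lambda|\le\lambda^{-\eps}\}$ tends to zero as $\lambda\to\infty$, for every $\eps>0$.
\end{corollary}

All these results follow from a single weighted inequality, Theorem \ref{th4} below. It bounds $\int|u|^2w$ from below by the energies of the wave packets of $u$, each multiplied by the geometric mean of the weight $w$ along the packet. It may be viewed as a lower counterpart of the weighted restriction estimates of Mizohata--Takeuchi type, see \cite{CIW24}. For one direction of propagation, it is Jensen's inequality in a half-plane. This takes the place of the propagation of smallness for holomorphic functions used in \cite{SSY25,MZ25}, and it is available in every dimension because the paraboloid is convex. Summing over the directions costs a power of the frequency, and the main work is to remove this power. We show that, after averaging along a typical direction, $\log w$ is locally almost independent of one spatial variable. This permits an induction on the dimension.

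The bootstrapping of a best exponent against a lower-dimensional case is modeled on the work of Bourgain and Guth \cite{BG11} and Bourgain and Demeter \cite{BD15}, although we use no restriction or decoupling theorem. The principle that resonances lower the dimension is familiar from the study of quantum limits on tori \cite{J97,AM14}. Our count of resonant directions is a form of velocity averaging \cite{GLPS88}.

We now compare with earlier work. Exact observability means \eqref{obs} with $\eps=0$. It forces $\omega$ to be thick, and the converse holds for $d=1$, see \cite{HWW22,MPS21} and, for bounded potentials, \cite{SSY25}. For $d\ge2$, thick sets may miss entire strips of classical trajectories. To our knowledge, the published sufficient conditions then involve periodicity or some form of geometric control. Periodic open sets were treated in \cite{W17,T23}, and periodic measurable sets in the plane in \cite{LBM23}. Green, Jaye and Mitkovski \cite{GJM22} proved a Logvinenko--Sereda theorem for annuli on neighborhoods of sets with geometric control.

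On tori, exact observability is known for open sets \cite{J90,K92,AM14}, and for measurable subsets of $\T^2$ \cite{BZ19}. It is conjectured for all space-time sets of positive measure in every dimension. Burq and Zhu \cite{BZ25} reduced this conjecture to integrability estimates for free solutions. Corollary \ref{c:torus} proves it for the free equation up to the factor $\lambda^\eps$. The $L^p$ estimates of \cite{BD15} do not give this by H\"older's inequality: they only show that a solution is large on some set of measure $\lambda^{-\eps}$. We do not know whether one can take $\eps=0$ in our theorems, and we do not treat general potentials.

Let us state the consequences for control theory. By duality, Theorem \ref{th2} says that $\omega$ is thick if and only if, for all $T,\eps>0$, the equation
\[
i\partial_tu+\Delta u=\one_\omega h
\]
can be steered from any state in $H^\eps(\R^d)$ to any other such state by a control $h\in L^2(\omega\times(0,T))$. Consider next the damped Klein--Gordon equation
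\begin{equation}\label{KG}
\partial_t^2v-\Delta v+v+q(x)\partial_tv=0\quad\text{in }\R^d\times(0,\infty).
\end{equation}
Burq and Joly \cite{BJ16} proved logarithmic decay when the damping acts on a well-distributed family of balls. Wunsch \cite{W17} obtained the rate $t^{-1/2}$ for periodic damping. Almost the same rate holds whenever the damping acts on a thick set.

\begin{corollary}\label{c:wave}
Let $0\le q\in L^\infty(\R^d)$, and suppose that $\{q\ge c\}$ is thick for some $c>0$. Then for every $\eps>0$ the solutions of \eqref{KG} satisfy
\[
\|(v,\partial_tv)(t)\|_{H^1\times L^2}\le C_\eps(1+t)^{-\frac12+\eps}\|(v,\partial_tv)(0)\|_{H^2\times H^1}.
\]
\end{corollary}

Section \ref{s:weight} contains the weighted inequality. In Section \ref{s:spec} we deduce Theorem \ref{th1} and Corollary \ref{c:wave}. Theorems \ref{th2} and \ref{th3} and Corollary \ref{c:torus} are proved in Section \ref{s:obs}. Two elementary lemmas are left to the Appendix. The values of the positive constants $c$ and $C$ may change between occurrences.

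\section{Weighted propagation of smallness}\label{s:weight}
\subsection{Auxiliary estimates}
We write $z=(x,t)\in\R^d\times\R$. We allow $d=0$, and then $\R^0$ is a point of measure one. Let $\U_d$ be the class of functions
\[
F(x,t)=\int e^{i(x\cdot\eta-t\tau)}\widetilde F(\eta,\tau)\,d\eta\,d\tau,
\]
where $\widetilde F$ is square integrable and has compact support in the convex set $\{\tau\ge|\eta|^2\}$. The functions may take values in any separable Hilbert space, whose norm is denoted by $|\cdot|$. Each $F\in\U_d$ is entire, and is bounded and square integrable on $\R^{d+1}$.

For $s>0$ and $\xi\in\R^d$ we define
\begin{equation}\label{G}
G_{s,\xi}F(x,t)=e^{-s|\xi|^2}F(x-2is\xi,\,t-is).
\end{equation}
This operator multiplies $\widetilde F$ by $\exp(-s(\tau-|\eta|^2)-s|\eta-\xi|^2)$. It therefore preserves $\U_d$ and selects the frequencies near the point $(\xi,|\xi|^2)$. By Plancherel's theorem,
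\begin{equation}\label{planch}
s^{d/2}\int_{\R^d}\|G_{s,\xi}F\|_{L^2}^2\,d\xi\le(\pi/2)^{d/2}\|F\|_{L^2}^2.
\end{equation}
We also introduce the even probability densities
\[
\Gamma(x,t)=\frac1{\pi(1+t^2)}\,\frac{e^{-|x|^2/(2(1+t^2))}}{(2\pi(1+t^2))^{d/2}},\qquad
\Gamma_{s,\xi}(x,t)=s^{-1-d/2}\,\Gamma\Big(\frac{x-2t\xi}{\sqrt s},\frac ts\Big).
\]
They are related to the Gaussian packets by
\begin{equation}\label{packet}
\Gamma_{1,\xi}(x-y,t)=\frac{|e^{it\Delta}g_{y,\xi}(x)|^2}{\pi(1+t^2)}.
\end{equation}
The next two lemmas are proved in the Appendix. The first is a continuous version of the classical fact that the Mahler measure of a polynomial dominates the coefficients at the vertices of its Newton polytope.

\begin{lemma}\label{l:jensen}
If $F\in\U_d$, then $\log|G_{s,\xi}F|^2\le \frac d2+\Gamma_{s,\xi}*\log|F|^2$ on $\R^{d+1}$.
\end{lemma}

\begin{lemma}\label{l:kernel}
The following estimates hold with $C=C(d)$.\\
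(i) $\|\nabla_x^j(\partial_t+2\xi\cdot\nabla_x)^k\Gamma_{s,\xi}\|_{L^1}\le Cs^{-j/2-k}$ for $j+k\le2$.\\
(ii) $\|\partial_s\Gamma_{s,\xi}\|_{L^1}\le C/s$ and $\|\nabla_\xi\Gamma_{s,\xi}\|_{L^1}\le C\sqrt s$.\\
(iii) $\int|\mu^d\Gamma(\mu x,t)-\Gamma(x,t)|\,dz\le C(\mu-1)$ for $\mu\ge1$.\\
(iv) $\int_{|z|\ge R}(\Gamma_{s,\xi}+\sqrt s\,|\nabla_x\Gamma_{s,\xi}|)\,dz\le C(1+|\xi|)/R$ for $s\le1$ and $R>0$.
\end{lemma}

\subsection{The weighted inequality}
Let $A_d(N,m)$ be the least constant such that
\begin{equation}\label{A}
s^{d/2}\int_{|\xi-\zeta|\le N/\sqrt s}\int|G_{s,\xi}F|^2\,e^{\Gamma_{s,\xi}*\psi}\,dz\,d\xi\le A_d(N,m)\int|F|^2e^\psi\,dz
\end{equation}
for all $F\in\U_d$, with values in any Hilbert space, and all measurable $\psi:\R^{d+1}\to[0,m]$. This constant is nondecreasing in $N$ and $m$. It does not depend on $s$ or $\zeta$, because the scaling and Galilean transformations
\begin{equation}\label{sym}
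F(x,t)\mapsto F(\sqrt s\,x,st),\qquad F(x,t)\mapsto e^{-i(x\cdot\zeta+t|\zeta|^2)}F(x+2t\zeta,t)
\end{equation}
preserve $\U_d$ and reduce \eqref{A} to the case $s=1$, $\zeta=0$.

Lemma \ref{l:jensen} and the convexity of the exponential give
\[
|G_{s,\xi}F|^2e^{\Gamma_{s,\xi}*\psi}\le e^{d/2}\,\Gamma_{s,\xi}*(|F|^2e^\psi).
\]
Integrating, we obtain, for all $m$,
\begin{equation}\label{crude}
A_d(N,m)\le C(d)N^d,\qquad A_0(N,m)\le1.
\end{equation}
For weights $e^\psi$ of polynomial size, the power of $N$ can be removed.

\begin{theorem}\label{th4}
For all $d\ge0$, $M\ge1$ and $\eps>0$ there is $C$ such that
\[
A_d(N,M\log N)\le CN^\eps\quad\text{for all }N\ge2.
\]
\end{theorem}

In the next three lemmas we fix $d\ge1$ and $M\ge1$, and assume that
\begin{equation}\label{param}
K\ge K_0(d,M),\qquad N\ge K^5,\qquad 0\le m\le M\log K,
\end{equation}
where $K_0$ is sufficiently large. The constants depend only on $d$ and $M$.

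\subsection{Weights with a flat direction}
For $\zeta\in\R^d$ consider the sheared balls
\[
\mathbb B_\zeta(z,r)=z+\{(y+2\sigma\zeta,\sigma):|y|^2+\sigma^2\le r^2\}.
\]
Given $\phi\in C^1(\R^{d+1})$, we call a point $z$ \emph{$\zeta$-flat} for $\phi$ if there is a unit vector $e\in\R^d$ such that $|e\cdot\nabla_x\phi|\le K^{-3}$ on $\mathbb B_\zeta(z,K^3)$. At such points we only pay the constant of dimension $d-1$.

\begin{lemma}\label{l:flat}
Let $\phi:\R^{d+1}\to[0,m]$ be $C^1$, and let $\mathcal G$ be the set of its $\zeta$-flat points. Then for $F\in\U_d$,
\[
\int_{|\xi-\zeta|\le K}\int_{\mathcal G}|G_{1,\xi}F|^2e^{\Gamma_{1,\xi}*\phi}\,dz\,d\xi\le CA_{d-1}(2K,m)\int|F|^2e^\phi\,dz.
\]
\end{lemma}

\begin{proof}
By \eqref{sym} we may assume that $\zeta=0$.

Suppose first that a weight $\psi:\R^{d+1}\to[0,m]$ is constant in a spatial direction. After a rotation, it does not depend on $x_1$, where $x=(x_1,x')$. For $U\in\U_d$, let $U^\flat(x',t)$ be the function
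\[
\eta_1\mapsto e^{it\eta_1^2}(\mathcal F_1U)(\eta_1,x',t),
\]
where $\mathcal F_1$ is the unitary Fourier transform in $x_1$. The time frequency of $U^\flat$ is $\tau-\eta_1^2\ge|\eta'|^2$. Thus $U^\flat\in\U_{d-1}$, with values in $L^2(d\eta_1)$, and $|U^\flat|^2=\int|U|^2dx_1$. Comparing the multipliers, we see that $(G_{1,\xi}U)^\flat=e^{-(\eta_1-\xi_1)^2}G_{1,\xi'}U^\flat$. Hence
\[
\iint|G_{1,\xi}U|^2\,dx_1\,d\xi_1=\sqrt{\pi/2}\;|G_{1,\xi'}U^\flat|^2.
\]
The integral of $\Gamma_{1,\xi}$ in $x_1$ is the kernel $\Gamma_{1,\xi'}$ of dimension $d-1$. Therefore
\begin{equation}\label{cyl}
\int_{|\xi|\le2K}\int|G_{1,\xi}U|^2e^{\Gamma_{1,\xi}*\psi}\,dz\,d\xi\le \sqrt{\pi/2}\,A_{d-1}(2K,m)\int|U|^2e^\psi\,dz.
\end{equation}

We now localize. Let $\chi$ be the Fourier transform of a smooth probability density supported in the ball of radius $1/10$ in $\R^{d+1}$, normalized by $\chi(0)=1$. Then $\chi$ is a Schwartz function, and $|\chi(w)|\ge1/2$ for $w\in\C^{d+1}$ with $|w|\le2$. Choose a maximal $K^2$-separated set $\{z_j\}\subset\mathcal G$. Fix $j$, translate $z_j$ to the origin, and let $e$ be the corresponding direction. The function $\phi_j(x,t)=\phi(x-(x\cdot e)e,t)$ is constant in the direction $e$, takes values in $[0,m]$, and satisfies $|\phi_j-\phi|\le1$ for $|z|\le K^3$.

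Put $\mu=(1+K^{-2})^{1/2}$, and define $U$ and $\psi$ by
\[
U(\mu x,t)=e^{-it}\chi(z/K^2)F(z),\qquad\psi(\mu x,t)=\phi_j(z).
\]
The frequencies of $U$ have the form $((\eta+k)/\mu,\tau+1+\sigma)$ with $\tau\ge|\eta|^2$ and $|k|,|\sigma|\le K^{-2}$. By the Cauchy--Schwarz inequality,
\[
|\eta+k|^2/\mu^2\le|\eta|^2+K^2|k|^2\le\tau+1+\sigma,
\]
so $U\in\U_d$. Let $|z|\le K^2$ and $|\xi|\le K$. From \eqref{G} we get
\[
|G_{1,\mu\xi}U(\mu x,t)|=e^{-1-|\xi|^2/K^2}\Big|\chi\Big(\frac{x-2i\xi}{K^2},\frac{t-i}{K^2}\Big)\Big|\,|G_{1,\xi}F(z)|\ge c\,|G_{1,\xi}F(z)|.
\]
Moreover, $\Gamma_{1,\mu\xi}*\psi(\mu x,t)$ is the value at $z$ of the convolution of $\phi_j$ with the kernel $\mu^d\Gamma(\mu(x-2t\xi),t)$. Parts (iii) and (iv) of Lemma \ref{l:kernel} give
\[
\Gamma_{1,\mu\xi}*\psi(\mu x,t)\ge\Gamma_{1,\xi}*\phi_j(z)-CmK^{-2}\ge\Gamma_{1,\xi}*\phi(z)-C.
\]
Thus \eqref{cyl} implies
\[
\int_{|\xi|\le K}\int_{|z|\le K^2}|G_{1,\xi}F|^2e^{\Gamma_{1,\xi}*\phi}\,dz\,d\xi\le CA_{d-1}(2K,m)\int|\chi(z/K^2)|^2|F|^2e^{\phi_j}\,dz.
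\]
We have $|\chi(z/K^2)|e^{\phi_j}\le Ce^\phi$ everywhere. For $|z|\le K^3$ this follows from $\phi_j\le\phi+1$. For $|z|>K^3$ it follows from $|\chi(z/K^2)|\le CK^{-M}\le Ce^{-m}$ and $\phi\ge0$. Finally, we undo the translation and sum in $j$, using $\sum_j|\chi((z-z_j)/K^2)|\le C$.
\end{proof}

\subsection{Counting resonant directions}
Let $\psi:\R^{d+1}\to[0,m]$ be measurable. From now on in this section we write
\[
s=K^{-2},\qquad\psi_\zeta=\Gamma_{s,\zeta}*\psi,\qquad c_d=d(10d+22).
\]
The essential point of the next lemma is that the bound on the exceptional set does not depend on $N$.

\begin{lemma}\label{l:res}
For each cube $Q\subset\R^{d+1}$ of side $N^2$ there is a closed set $\Xi_Q\subset\R^d$ with $|\Xi_Q|\le K^{c_d}$ and the following property. If $|\zeta|\le2N$ and $\zeta\notin\Xi_Q$, then the points of $Q$ that are not $\zeta$-flat for $\psi_\zeta$ have measure at most $|Q|/K$.
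\end{lemma}

\begin{proof}
Let $h_\zeta=\Gamma_{s,\zeta}*(\psi\one_{5Q})$, and consider the nonnegative $d\times d$ matrix
\[
\mathcal M(\zeta)=\frac1{|Q|}\int_{\R^{d+1}}\nabla_xh_\zeta\otimes\nabla_xh_\zeta\,dz.
\]
The Fourier transform of $\Gamma$ is
\[
\widehat\Gamma(k,\varpi)=e^{-|k|^2/2}\int_\R\frac{e^{-t^2|k|^2/2}}{\pi(1+t^2)}\,e^{-it\varpi}\,dt.
\]
The nonoscillating factor under the integral has integral at most $1$ and total variation $2/\pi$. Hence $|\widehat\Gamma(k,\varpi)|^2\le e^{-|k|^2}\min(1,\varpi^{-2})$. By Plancherel's theorem,
\[
\mathcal M(\zeta)=\int k\otimes k\;\big|\widehat\Gamma\big(\sqrt s\,k,\,s(\varpi+2k\cdot\zeta)\big)\big|^2\,d\nu(k,\varpi),
\]
where the measure $\nu$ does not depend on $\zeta$ and has mass $|Q|^{-1}\int_{5Q}\psi^2\le Cm^2$. The Cauchy--Binet formula gives
\[
\det\mathcal M(\zeta)\le\int\det(k_1,\dots,k_d)^2\prod_{j=1}^de^{-s|k_j|^2}\min\big(1,|s(\varpi_j+2k_j\cdot\zeta)|^{-2}\big)\,d\nu(k_j,\varpi_j).
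\]
Only linearly independent $k_1,\dots,k_d$ contribute. For these, the integral in $\zeta$ of the product of the minima equals $(2/s)^d|\det(k_1,\dots,k_d)|^{-1}$. Since $|\det(k_1,\dots,k_d)|\le\prod|k_j|$ and $|k|e^{-s|k|^2}\le s^{-1/2}$, we obtain
\begin{equation}\label{det}
\int_{\R^d}\det\mathcal M(\zeta)\,d\zeta\le CK^{3d}m^{2d}\le K^{4d}.
\end{equation}
Let $p=10d+18$, and let $\Xi_Q$ be the set where all eigenvalues of $\mathcal M(\zeta)$ are at least $K^{-p}$. Then \eqref{det} yields $|\Xi_Q|\le K^{(p+4)d}=K^{c_d}$.

Now let $|\zeta|\le2N$ and $\zeta\notin\Xi_Q$. There is a unit vector $e$ such that $v=e\cdot\nabla_xh_\zeta$ satisfies $\int v^2\le K^{-p}|Q|$. By Lemma \ref{l:kernel} (iv) and \eqref{param},
\[
|e\cdot\nabla_x\psi_\zeta-v|\le CmK/N\le K^{-3}/2\quad\text{on }3Q.
\]
Suppose that $z\in Q$ is not $\zeta$-flat. The ball $\mathbb B_\zeta(z,K^3)$ lies in $3Q$, so it contains a point $z'$ with $|v(z')|\ge K^{-3}/2$. Lemma \ref{l:kernel} (i) gives
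\[
|\nabla_xv|+|(\partial_t+2\zeta\cdot\nabla_x)v|\le CmK^3\le K^4.
\]
Thus $|v|\ge K^{-3}/4$ on $\mathbb B_\zeta(z',K^{-7}/4)$, and
\[
\int_{\mathbb B_\zeta(z,2K^3)}v^2\ge cK^{-7d-13}.
\]
We integrate this inequality over all such $z$. By Fubini's theorem, their measure is at most $CK^{7d+13}K^{3d+3}K^{-p}|Q|=CK^{-2}|Q|\le|Q|/K$.
\end{proof}

\subsection{Main Lemma}
\begin{lemma}\label{l:main}
Under the assumptions \eqref{param},
\[
A_d(N^5,m)\le CA_d(N^4,m)\Big(A_d(2N/K,m)\,A_{d-1}(2K,m)+K^{c_d}\Big).
\]
\end{lemma}

\begin{proof}
Let $F\in\U_d$ and $0\le\psi\le m$, normalized by $\int|F|^2e^\psi=1$. Put $S=N^8$ and $S_*=S+1+s$. We use the definition \eqref{A} at the scale $S_*$. Since $N^5/\sqrt{S_*}\le N$ and $S_*\le2S$, it suffices to estimate
\[
J=S^{d/2}\int_{|\xi_*|\le N}\int|G_{S_*,\xi_*}F|^2e^{\Gamma_{S_*,\xi_*}*\psi}\,dz\,d\xi_*.
\]

\textbf{Step 1} (factorization). Write $F_\zeta=G_{s,\zeta}F$, and consider the region
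\[
\mathcal R=\{(\zeta,\xi,\xi_1):\ |\zeta|\le2N,\ |\xi-\zeta|\le K,\ |\xi_1-\xi|\le1\}.
\]
Define $\xi_*$ by $S_*\xi_*=S\xi_1+\xi+s\zeta$. By \eqref{G}, we have $G_{S,\xi_1}G_{1,\xi}F_\zeta=e^{-b}G_{S_*,\xi_*}F$, where
\[
b=S|\xi_1|^2+|\xi|^2+s|\zeta|^2-S_*|\xi_*|^2=\min_{y\in\R^d}\big(S|\xi_1-y|^2+|\xi-y|^2+s|\zeta-y|^2\big).
\]
Taking $y=\xi_1$ shows that $b\le5$ on $\mathcal R$. The map $(\zeta,\xi,\xi_1)\mapsto(\xi_*,\xi-\zeta,\xi_1-\xi)$ preserves measure. The image of $\mathcal R$ contains the product of the balls of radii $N$, $K$ and $1$. Consequently,
\begin{equation}\label{factor}
J\le CS^{d/2}K^{-d}\int_{\mathcal R}\int|G_{S,\xi_1}G_{1,\xi}F_\zeta|^2e^{\Gamma_{S_*,\xi_*}*\psi}\,dz\,d\xi_1\,d\xi\,d\zeta.
\end{equation}

\textbf{Step 2} (removing a sparse set from the weight). Partition $\R^{d+1}$ into cubes $Q$ of side $N^2$. For $|\zeta|\le2N$, let $\mathcal G_\zeta$ be the set of $\zeta$-flat points of $\psi_\zeta$. Let $\mathcal Y_\zeta$ be the union of the cubes with $\zeta\in\Xi_Q$, and let $\mathcal X_\zeta$ be the complement of $\mathcal G_\zeta\cup\mathcal Y_\zeta$. These sets are jointly measurable in $(z,\zeta)$, since flatness is a closed condition. Lemma \ref{l:res} gives $|\mathcal X_\zeta\cap Q|\le|Q|/K$ for every $Q$. Define
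\[
\phi_{\zeta,\xi}=(1-\one_{\mathcal X_\zeta})\,\Gamma_{1,\xi}*\psi_\zeta,
\]
which takes values in $[0,m]$. We claim that on $\mathcal R$,
\begin{equation}\label{compare}
\Gamma_{S_*,\xi_*}*\psi\le\Gamma_{S,\xi_1}*\phi_{\zeta,\xi}+C.
\end{equation}

Indeed, $|\xi_*-\xi_1|\le2/S$ and $S_*-S\le2$, so Lemma \ref{l:kernel} (ii) gives $\|\Gamma_{S_*,\xi_*}-\Gamma_{S,\xi_1}\|_{L^1}\le CN^{-4}$. By part (i) and $|\xi_1|\le3N$, we have $\|\nabla_z\Gamma_{S,\xi_1}\|_{L^1}\le CN^{-3}$. By part (iv), the kernel $\Gamma_{1,\xi}*\Gamma_{s,\zeta}$ has mass at most $C/N$ outside $\{|z|\le N^2\}$. These three facts imply
\[
\|\Gamma_{S_*,\xi_*}-\Gamma_{S,\xi_1}*\Gamma_{1,\xi}*\Gamma_{s,\zeta}\|_{L^1}\le C/N.
\]
Next, if $g$ is any translate of $\Gamma_{S,\xi_1}$, the Poincar\'e inequality on each cube gives
\[
\int_{\mathcal X_\zeta}g\le\sum_Q\Big(\frac1K\int_Qg+CN^2\int_Q|\nabla_zg|\Big)\le\frac CK.
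\]
The last two estimates prove \eqref{compare}, because $m\le M\log K$.

We insert \eqref{compare} into \eqref{factor}. For fixed $\zeta$ and $\xi$, we apply \eqref{A} at the scale $S$ to the function $G_{1,\xi}F_\zeta$ and the weight $\phi_{\zeta,\xi}$. Since $N^4/\sqrt S=1$, we get $J\le CA_d(N^4,m)J'$, where
\[
J'=K^{-d}\int_{|\zeta|\le2N}\int_{|\xi-\zeta|\le K}\int|G_{1,\xi}F_\zeta|^2e^{\phi_{\zeta,\xi}}\,dz\,d\xi\,d\zeta.
\]

\textbf{Step 3} (the three parts of $J'$). On $\mathcal X_\zeta$ we have $e^{\phi_{\zeta,\xi}}=1$. Using \eqref{planch} twice, we see that this part of $J'$ is at most $C\|F\|_{L^2}^2\le C$.

On $\mathcal G_\zeta$ we apply Lemma \ref{l:flat} to $F_\zeta$ and $\psi_\zeta$, and then \eqref{A} at the scale $s=K^{-2}$. This part is at most
\[
CA_{d-1}(2K,m)\,s^{d/2}\int_{|\zeta|\le2N}\int|F_\zeta|^2e^{\psi_\zeta}\,dz\,d\zeta\le CA_{d-1}(2K,m)\,A_d(2N/K,m).
\]

On $\mathcal Y_\zeta$ we use Lemma \ref{l:jensen} directly. Let $\Gamma'=\Gamma_{1,\xi}*\Gamma_{s,\zeta}$. For a cube $Q$ with center $z_Q$, put $w_Q(z)=(1+|z-z_Q|/N^2)^{-d-2}$. Lemma \ref{l:kernel} (iv) shows that $\Gamma'*\log w_Q\ge-C$ on $Q$. Applying Lemma \ref{l:jensen} twice, we obtain on $Q$
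\[
|G_{1,\xi}F_\zeta|^2e^{\phi_{\zeta,\xi}}\le C\exp\big(\Gamma'*\log(|F|^2e^\psi w_Q)\big)\le C\,\Gamma'*(|F|^2e^\psi w_Q).
\]
We integrate over $z\in Q$, $|\xi-\zeta|\le K$ and $\zeta\in\Xi_Q$ with $|\zeta|\le 2N$. Since $\sum_Qw_Q\le C$, this part of $J'$ is at most
\[
C\sum_Q|\Xi_Q|\int|F|^2e^\psi w_Q\,dz\le CK^{c_d}.
\]
Adding the three parts proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th4}}
Define
\[
\alpha_d=\sup_{M\ge1}\ \limsup_{N\to\infty}\frac{\log A_d(N,M\log N)}{\log N}.
\]
We must show that $\alpha_d\le0$. By \eqref{crude}, we have $\alpha_d\le d$, which settles the case $d=0$. Suppose that $\alpha_{d-1}\le0$ and $\alpha=\alpha_d>0$. Let $\kappa=\min(1/5,\alpha/(2c_d))$.

Fix $M$, and take $K=N^\kappa$ and $m=M\log N^5$. For large $N$, the assumptions \eqref{param} hold with $5M/\kappa$ in place of $M$. By Lemma \ref{l:main} and the definition of the exponents,
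\[
A_d(N^5,m)\le N^{4\alpha+o(1)}\big(N^{(1-\kappa)\alpha}+N^{\alpha/2}\big)\le N^{(5-\kappa)\alpha+o(1)}.
\]
Since $\kappa$ does not depend on $M$, it follows that $\alpha\le(1-\kappa/5)\alpha$. This contradiction completes the induction and the proof of Theorem \ref{th4}.

\section{Spectral inequalities: case of arbitrary intervals}\label{s:spec}
\subsection{Proof of Theorem \ref{th1}}
By scaling we assume that $a=1$. We may take $\ell\ge1$ and $\eps\le1$. By \eqref{LS}, we may also assume that $\lambda$ is large in terms of $d,\delta,\eps$. Put
\[
s=\ell^{-1/2},\qquad N=2\sqrt\lambda,\qquad \mathcal B=\{\xi:|\xi|\le N/\sqrt s\}.
\]
We lift $f$ to $\R^{d+1}$ by setting
\begin{equation}\label{theta}
F(x,t)=\vartheta(t)e^{-i\lambda t}f(x),\qquad\vartheta(t)=\int_0^1e^{-it\tau}\,d\tau.
\end{equation}
Since $|\eta|^2\le\lambda$ on the support of $\widehat f$, we have $F\in\U_d$. Moreover,
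\[
G_{s,\xi}F=\vartheta(t-is)e^{-i\lambda t}f_\xi(x),\qquad\widehat{f_\xi}(\eta)=e^{-s(\lambda-|\eta|^2)-s|\eta-\xi|^2}\widehat f(\eta),
\]
and $\|\vartheta(\cdot-is)\|_{L^2}\ge e^{-1}\|\vartheta\|_{L^2}$.

Take $\psi=m\one_{\omega\times\R}$. The function $\Gamma_{s,\xi}*\one_{\omega\times\R}$ depends only on $x$ and is an average of translates of $\one_\omega$. Its mean over each cube $x+[0,1]^d$ is therefore at least $\delta$. Hence the set $\omega_\xi\subset\R^d$ where it is at least $\delta/2$ satisfies \eqref{thick} with $a=1$ and density $\delta/2$. From \eqref{A} we get
\begin{equation}\label{sp1}
s^{d/2}\int_{\mathcal B}\|f_\xi\|^2_{L^2(\omega_\xi)}\,d\xi\le CA_d(N,m)e^{-\delta m/2}\big(e^m\|f\|_{L^2(\omega)}^2+\|f\|_{L^2}^2\big).
\end{equation}

We next bound the left side from below. For $r\ge1$, let $f_\xi^r$ be the part of $f_\xi$ with frequencies in $\{|\eta-\xi|>r\}$. Applying \eqref{LS} to $e^{-i\xi\cdot x}(f_\xi-f_\xi^r)$ on $\omega_\xi$ gives
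\[
\|f_\xi\|_{L^2}^2\le3e^{C_1r}\big(\|f_\xi\|^2_{L^2(\omega_\xi)}+\|f^r_\xi\|_{L^2}^2\big),\qquad C_1=C_1(d,\delta).
\]
If $\eta$ is in the support of $\widehat f$, then $s(\lambda-|\eta|^2)\le\sqrt\ell$, and $\mathcal B$ contains the ball $\{|\xi-\eta|\le s^{-1/2}\}$. By Plancherel's theorem,
\[
s^{d/2}\int_{\mathcal B}\|f_\xi\|_{L^2}^2\,d\xi\ge ce^{-2\sqrt\ell}\|f\|_{L^2}^2,\qquad s^{d/2}\int_{\mathcal B}\|f^r_\xi\|_{L^2}^2\,d\xi\le Ce^{-sr^2}\|f\|_{L^2}^2.
\]
Choose $r=C_2\sqrt\ell$, so that $sr^2=C_2^2\sqrt\ell$. If $C_2=C_2(d,\delta)$ is large enough, the term containing $f_\xi^r$ can be absorbed. Together with \eqref{sp1}, this yields
\begin{equation}\label{sp2}
\|f\|_{L^2}^2\le e^{C_3\sqrt\ell}A_d(N,m)e^{-\delta m/2}\big(e^m\|f\|_{L^2(\omega)}^2+\|f\|_{L^2}^2\big)
\end{equation}
for every $m\ge0$, where $C_3=C_3(d,\delta)$. If the factor before the parentheses is at most $1/2$, then $\|f\|^2_{L^2}\le e^m\|f\|^2_{L^2(\omega)}$. It remains to choose $m$.

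\textbf{Case 1} ($\sqrt\ell\le\log N$). Take $m=2C_3\delta^{-1}\sqrt\ell+2\eps\log N$. Then $m\le M\log N$ with $M=M(d,\delta)$. The factor equals $A_d(N,m)N^{-\delta\eps}$, which is at most $1/2$ for large $N$ by Theorem \ref{th4}.

\textbf{Case 2} ($\sqrt\ell>\log N$). By \eqref{crude}, we have $A_d(N,m)\le Ce^{d\sqrt\ell}$ for every $m$. We can take $m=C_4(d,\delta)\sqrt\ell$.

In both cases \eqref{spec} follows.

\subsection{Decay of damped waves}
\begin{proof}[Proof of Corollary \ref{c:wave}]
Let $\omega=\{q\ge c\}$ and $f\in H^2(\R^d)$. For real $\tau$ with $|\tau|\ge1/2$, we apply Theorem \ref{th1} to the projection of $f$ to the energies in $[\tau^2-2,\tau^2+1]$. The remaining part has norm at most $\|(H+1-\tau^2)f\|_{L^2}$. Thus, for every $\eps>0$,
\[
\|f\|_{L^2}\le C|\tau|^{\eps/2}\big(\|(H+1-\tau^2)f\|_{L^2}+\|f\|_{L^2(\omega)}\big).
\]
Let $L_\tau=H+1-\tau^2+i\tau q$. The imaginary part of $\langle L_\tau f,f\rangle$ gives $|\tau|\|\sqrt qf\|_{L^2}^2\le\|L_\tau f\|_{L^2}\|f\|_{L^2}$. Hence
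\[
\|f\|_{L^2}\le C|\tau|^{\eps/2}\big(\|L_\tau f\|_{L^2}+|\tau|^{1/2}\|L_\tau f\|_{L^2}^{1/2}\|f\|_{L^2}^{1/2}\big),
\]
and so $\|f\|_{L^2}\le C|\tau|^{1+\eps}\|L_\tau f\|_{L^2}$. For $|\tau|\le1/2$, the operator $L_\tau$ is coercive. Since $L_\tau^*=L_{-\tau}$, it is invertible for every real $\tau$. The real part of $\langle L_\tau f,f\rangle$ and duality then give
\[
\|L_\tau^{-1}\|_{H^{-j}\to H^k}\le C|\tau|^{1+\eps+j+k}\quad\text{for }j,k\in\{0,1\},\ |\tau|\ge1.
\]

The equation \eqref{KG} defines a contraction semigroup on $H^1\times L^2$ with generator $\mathcal A(v_0,v_1)=(v_1,-(H+1)v_0-qv_1)$. Since every $L_\tau$ is invertible, $\mathcal A$ has no spectrum on $i\R$. For $\tau\ne0$, the solution of $(i\tau-\mathcal A)(v_0,v_1)=(f_0,f_1)$ is
\[
v_1=L_\tau^{-1}(i\tau f_1-(H+1)f_0),\qquad v_0=(v_1+f_0)/(i\tau).
\]
Therefore $\|(i\tau-\mathcal A)^{-1}\|=O(|\tau|^{2+\eps})$. The theorem of Borichev and Tomilov \cite{BT10} states that, for a bounded semigroup on a Hilbert space whose generator has no imaginary spectrum, a resolvent bound $O(|\tau|^p)$ implies $\|e^{t\mathcal A}\mathcal A^{-1}\|=O(t^{-1/p})$. Taking $p=2+\eps$ proves the corollary.
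\end{proof}

\section{Observability for the Schr\"odinger equation}\label{s:obs}
\subsection{Proof of Theorem \ref{th3}}
Let $\Pi_N=P_{[0,N^2]}(H)$ and $u=e^{it\Delta}u_0$. We prove a slightly stronger statement: under \eqref{test}, for every $\eps\in(0,1)$ there are $\beta,C>0$ such that
\begin{equation}\label{low}
\|\Pi_Nu_0\|_{L^2}^2\le CN^\eps\|u\|_{L^2(E)}^2+CN^{-\beta}\|u_0\|_{L^2}^2
\end{equation}
for all $u_0\in L^2(\R^d)$ and $N\ge2$. Theorem \ref{th3} follows by taking $N=\max(N_0,\sqrt\lambda)$, where $N_0$ is so large that the last term can be absorbed.

By \eqref{packet} and \eqref{test},
\[
\Gamma_{1,\xi}*\one_E(y,0)\ge2\theta,\qquad\theta=\frac\gamma{2\pi(1+T^2)},
\]
for all $y$ and $\xi$. By Lemma \ref{l:kernel} (i), the function $t\mapsto\Gamma_{1,\xi}*\one_E(y+2t\xi,t)$ is Lipschitz with a constant depending only on $d$. Hence $\Gamma_{1,\xi}*\one_E\ge\theta$ on $\R^d\times[-c\theta,c\theta]$.

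By density we may assume that $\widehat{u_0}$ has compact support. Let $F=\vartheta(t)u$, with $\vartheta$ as in \eqref{theta}. Then $F\in\U_d$. The function $G_{1,\xi}F$ is the product of $\vartheta(t-i)$, which does not vanish, and the solution whose initial Fourier transform is $e^{-|\eta-\xi|^2}\widehat{u_0}(\eta)$. We apply \eqref{A} with $s=1$, $\zeta=0$ and $\psi=m\one_E$, and keep only $|t|\le c\theta$ on the left. This gives
\[
e^{\theta m}\|\Pi_Nu_0\|_{L^2}^2\le CA_d(2N,m)\big(e^m\|u\|_{L^2(E)}^2+\|u_0\|_{L^2}^2\big).
\]
Take $m=\eps\log N$. Theorem \ref{th4} gives $A_d(2N,m)\le CN^{\theta\eps/2}$, and \eqref{low} follows with $\beta=\theta\eps/2$.

\subsection{Proof of Theorem \ref{th2}}
Let $\omega$ be thick and assume, as we may, that $\eps<1$. By \eqref{packet}, the set $E=\omega\times(0,T/2)$ satisfies \eqref{test}. Write $\mathcal O=\|u\|_{L^2(\omega\times(0,T))}$. For $N\ge2$ with $N^{-2}\le T/2$, consider the solution
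\[
u_N(t)=N^2\int_0^{N^{-2}}u(t+r)\,dr.
\]
It satisfies $\|u_N\|_{L^2(E)}\le\mathcal O$. It is obtained from $u$ by a Fourier multiplier whose modulus is at least $1/2$ for $|\eta|\le N$, and at most $\min(1,2N^2/|\eta|^2)$ everywhere. Applying \eqref{low} to $u_N$, we find
\[
\|\Pi_Nu_0\|_{L^2}^2\le CN^\eps\mathcal O^2+CN^{-\beta}\sum_{j\ge0}2^{-4j}\|\Pi_{2^jN}u_0\|_{L^2}^2.
\]
The quantity $X=\sup_{N\ge N_0}N^{-\eps}\|\Pi_Nu_0\|_{L^2}^2$ is finite and satisfies $X\le C\mathcal O^2+CN_0^{-\beta}X$. For $N_0$ large we obtain $X\le C\mathcal O^2$. Thus
\[
\|u_0\|_{H^{-\eps}}^2\le C\sum_{j\ge0}2^{-2j\eps}\|\Pi_{2^jN_0}u_0\|_{L^2}^2\le C\mathcal O^2,
\]
and (i) implies (ii). Clearly (ii) implies (iii).

Finally, assume (iii). Testing \eqref{obs} on $g_{y,0}$ gives
\[
\int_\omega e^{-|x-y|^2/(2(1+T^2))}\,dx\ge c\quad\text{for all }y\in\R^d.
\]
For $R$ large, the region $|x-y|>R$ contributes at most $c/2$. Hence every ball of radius $R$ meets $\omega$ in a set of measure at least $c/2$, and $\omega$ is thick.

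\subsection{Sets of positive measure on tori}
\begin{proof}[Proof of Corollary \ref{c:torus}]
We lift $E$ and $u=e^{it\Delta}u_0$ periodically to $\R^d\times(0,T)$. For $0<t<T$, the function $|e^{it\Delta}g_{y,\xi}|^2$ is bounded from below on a fundamental domain centered at $y+2t\xi$. So the lifted set satisfies \eqref{test} with the constant $c(\T^d,T)\gamma$.

Let $\chi\ne0$ be a Schwartz function on $\R^d$ with frequencies in the unit ball, and apply Theorem \ref{th3} to $\chi(x/L)u_0(x)$. Since $u_0$ is a finite sum of exponentials, the corresponding solution differs from $\chi(x/L)u(x,t)$ by $o(L^{d/2})$ in $L^2(\R^d)$ as $L\to\infty$, uniformly for $0\le t\le T$. For a bounded periodic function $h$, the quantity $L^{-d}\int|\chi(x/L)|^2h\,dx$ tends to $\|\chi\|_{L^2}^2$ times the mean of $h$. Letting $L\to\infty$ proves the inequality.

For the last assertion, suppose that $\omega=\{|\phi_\lambda|\le\lambda^{-\eps}\}$ has measure at least $\gamma$. The inequality with $E=\omega\times(0,1)$ and exponent $\eps/2$ gives $1\le C\lambda^{-\eps/2}$, which bounds $\lambda$.
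\end{proof}

\begin{remark}
The argument also applies to the harmonic oscillator $H_1=-\Delta+|x|^2$. For $0<T<\pi/4$, the lens transform gives
\[
\int_0^T\|e^{-itH_1}u_0\|^2_{L^2(\omega)}\,dt=\int_E|e^{it\Delta}u_0|^2\,\frac{dx\,dt}{1+4t^2},
\]
where $E=\{(x,t):0<2t<\tan2T,\ x\in\sqrt{1+4t^2}\,\omega\}$. If $\omega$ is thick, then $E$ satisfies \eqref{test}. For $u_0\in Ran(P_{[0,\lambda]}(H_1))$ we have $\|\nabla u_0\|_{L^2}^2\le\lambda\|u_0\|_{L^2}^2$, so $\|u_0\|_{L^2}^2\le2\|\Pi_Nu_0\|_{L^2}^2$ when $N\ge2\sqrt\lambda$. Thus \eqref{low} yields
\[
\|u_0\|^2_{L^2}\le C_\eps\lambda^\eps\int_0^T\|e^{-itH_1}u_0\|^2_{L^2(\omega)}\,dt.
\]
\end{remark}

\section{Appendix}
\subsection{Proof of Lemma \ref{l:jensen}}
By \eqref{sym} we may take $s=1$. The function
\[
\sigma\mapsto e^{-i\sigma|\xi|^2}F(x+2\sigma\xi,t+\sigma)=\int e^{i(x\cdot\eta-t\tau)}e^{-i\sigma(\tau-2\xi\cdot\eta+|\xi|^2)}\widetilde F\,d\eta\,d\tau
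\]
is entire. It is bounded in the lower half-plane, because $\tau-2\xi\cdot\eta+|\xi|^2\ge|\eta-\xi|^2\ge0$ on the support of $\widetilde F$. Its value at $\sigma=-i$ is $G_{1,\xi}F(x,t)$. The logarithm of its norm is subharmonic, so
\begin{equation}\label{line}
\log|G_{1,\xi}F(x,t)|\le\int_\R\log|F(x+2\sigma\xi,t+\sigma)|\,\frac{d\sigma}{\pi(1+\sigma^2)}.
\end{equation}

Let $Y,Y'$ be independent standard Gaussian vectors in $\R^d$. The function $w\mapsto\log|F(w,t-i)|$ is subharmonic in $\C^d$ and is at most $C(1+|w|)$. The law of $Y-iY'$ is rotation invariant. We apply the mean value inequality at $w=x-2i\xi$ and use \eqref{G} together with $\E|\xi+Y'/2|^2=|\xi|^2+d/4$. This gives
\[
\log|G_{1,\xi}F(x,t)|\le\frac d4+\E\log|G_{1,\xi+Y'/2}F(x+Y,t)|.
\]
Inserting \eqref{line}, we obtain
\[
\log|G_{1,\xi}F(x,t)|\le\frac d4+\int_\R\E\log|F(x+2\sigma\xi+Y+\sigma Y',t+\sigma)|\,\frac{d\sigma}{\pi(1+\sigma^2)}.
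\]
Fubini's theorem applies because $F$ is bounded on $\R^{d+1}$. The vector $Y+\sigma Y'$ is Gaussian with covariance $(1+\sigma^2)I$, so the last integral equals $\Gamma_{1,\xi}*\log|F|(x,t)$. Multiplying by two proves the lemma.

\subsection{Proof of Lemma \ref{l:kernel}}
Let $r=|x|/\sqrt{1+t^2}$. We have
\[
\nabla_x\log\Gamma=-\frac x{1+t^2},\qquad\partial_t\log\Gamma=\frac{t\,(r^2-d-2)}{1+t^2}.
\]
Hence the derivatives of $\Gamma$ of order at most two, as well as $x\cdot\nabla_x\Gamma$, $t\partial_t\Gamma$ and $t\nabla_x\Gamma$, are bounded in modulus by $C(1+r)^4\Gamma$. Under the measure $\Gamma\,dz$, the vector $x/\sqrt{1+t^2}$ is a standard Gaussian independent of the Cauchy variable $t$. So all these functions are integrable. Parts (i)--(iii) follow by differentiation and a change of variables.

Since $|z|\le(1+r)\sqrt{1+t^2}$, the same independence gives
\[
\int_{|z|\ge R}(1+r)^4\,\Gamma\,dz\le\frac CR\int(1+r)^5\,\Gamma\,dz\le\frac CR.
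\]
For $s\le1$, the map $(x,t)\mapsto(\sqrt s\,x+2st\xi,st)$ carries $\Gamma\,dz$ to $\Gamma_{s,\xi}\,dz$ and has norm at most $1+2|\xi|$. This proves (iv).

\end{document}
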